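\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[small]{titlesec}
\usepackage[top=3.5cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{A multiplicative form of the Gaussian (B)-inequality and the
small-ball conjecture of Lata\l{}a and Oleszkiewicz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^n$ be an origin-symmetric convex set with inradius $w$ and
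Gaussian measure $\gamma(K)\le 1/2$. We prove that
$\gamma(tK)\le (te^{(1-t^2)/2})^{w^2}\gamma(K)$ for $t\in[0,1]$, where the base
is optimal for every $t$. This settles a conjecture of Lata\l{}a and
Oleszkiewicz and reaches its endpoint. The proof adapts to even functions the
multiplicative form of the Pr\'ekopa--Leindler inequality found by Armeniakos and
Ulivelli, and combines it with a maximum principle. The same method shows that
round cylinders are the exact extremizers for Laplace transforms of squared
Gaussian seminorms, and gives a dimension-free stability estimate of optimal
order for the (B)-inequality.
\end{abstract}

\section{Introduction}

Our starting point is the (B)-inequality of Cordero-Erausquin, Fradelizi, and
Maurey \cite{CFM}. Let $\gamma$ be the standard Gaussian measure on $\R^n$. By a
symmetric convex set we mean a closed convex set $K\subsetneq\R^n$ with
non-empty interior such that $K=-K$. For every such set, the function
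\begin{equation}\label{eq:B}
 \tau\mapsto\log\gamma(e^\tau K)\quad\text{is concave on }\R .
\end{equation}

One of the main uses of \eqref{eq:B} is to estimate the measure of small
dilates. Denote by $w=w(K)$ the inradius of $K$. Answering a question of
Vershynin, Lata\l{}a and Oleszkiewicz \cite{LO} combined \eqref{eq:B} with the
Gaussian isoperimetric inequality to show that, if $\gamma(K)\le1/2$, then
\begin{equation}\label{eq:LO}
 \gamma(tK)\le(2t)^{w^2/4}\,\gamma(K)\quad\text{for every }t\in[0,1].
\end{equation}
The Euclidean ball of measure $1/2$ has $w^2\sim n$, and the measure of its
small dilates is of order $t^n$. Hence the constant $1/4$ cannot be replaced by
a number larger than $1$. It is conjectured in \cite{LO} that it can be replaced
by any smaller number. That is, for every $\kappa\in(0,1)$ there should exist
$C(\kappa)$ and $w_0(\kappa)$, independent of $n$, such that
\begin{equation}\label{eq:conj}
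 \gamma(tK)\le\bigl(C(\kappa)\,t\bigr)^{\kappa w^2}\gamma(K)
 \quad\text{for every }t\in[0,1],
\end{equation}
whenever $\gamma(K)\le1/2$ and $w\ge w_0(\kappa)$.

Estimates of this type were applied to Dvoretzky's theorem by Klartag and
Vershynin \cite{KV}, and extended to Gaussian mixtures by Eskenazis, Nayar, and
Tkocz \cite{ENT}. Paouris and Valettas \cite{PV} obtained an exponent governed
by the variance of the norm associated with $K$; see also their work with
Tikhomirov \cite{PTV}. The latter bounds are much stronger than \eqref{eq:LO}
for superconcentrated norms, but they lose an absolute constant in the exponent,
and this constant is the subject of \eqref{eq:conj}. The recent preprint
\cite{OpenAI} on the logarithmic Brunn--Minkowski conjecture extends
\eqref{eq:B} to all even log-concave measures. What is needed here is instead a
sharp lower bound on the amount of concavity in \eqref{eq:B}. We are not aware
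of an earlier proof of \eqref{eq:conj}.

\medskip

In this paper we obtain such a lower bound, and deduce \eqref{eq:conj} with
$\kappa=1$, $C=\sqrt e$, and no restriction on $w$.

\paragraph{A multiplicative form of the (B)-inequality.}
The guiding idea is due to Armeniakos and Ulivelli \cite{AU}. They perturbed a
convex body and a log-concave density at the same time, and obtained the
Cauchy--Schwarz-type inequality
\begin{equation}\label{eq:AU}
 \langle\rho,\varphi\rangle_{\rm I}^2\le
 \langle\rho,\rho\rangle_{\rm P}\,\langle\varphi,\varphi\rangle_{\rm BL}.
\end{equation}
Here $\rho$ is a normal velocity of the boundary and $\varphi$ is a function on
the body. The factors on the right are the deficits in the boundary Poincar\'e
inequality and in the Brascamp--Lieb inequality \cite{BL76}, and the term on the
left measures how the mean of $\varphi$ responds to the motion of the boundary.
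Since $\varphi$ is a free parameter, each choice of it bounds from below the
concavity of the measure in the direction $\rho$.

We need a version of \eqref{eq:AU} for dilations in which symmetry is used to
decrease both factors. We call $\varphi:\R^n\to\R$ a test function if it is
even, locally Lipschitz, and its gradient grows at most polynomially. Let
$g:\R^n\to[0,\infty)$ be even and log-concave, with $\int g\di\gamma>0$, and set
\[
 \Sc(\tau)=\log\int_{\R^n} g(e^{-\tau}x)\di\gamma(x),\qquad
 \di\mu_\tau(x)=e^{-\Sc(\tau)}g(e^{-\tau}x)\di\gamma(x),\qquad \mu=\mu_0 .
\]
For test functions $\varphi,\psi$ we define
\[
 {\rm P}=-\Sc''(0),\qquad
 {\rm I}(\varphi)=\frac{\mathrm d}{\mathrm d\tau}\Big|_{\tau=0}
 \int\varphi\di\mu_\tau,\qquad
 \langle\varphi,\psi\rangle_\mu=\frac12\int\langle\nabla\varphi,\nabla\psi\rangle
 \di\mu-\Cov_\mu(\varphi,\psi).
\]
When $g$ is the indicator function of $K$, the inequality ${\rm P}\ge0$ is the
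infinitesimal form of \eqref{eq:B}.

\begin{theorem}\label{thm:mult}
For every $g$ as above and every test function $\varphi$, the numbers ${\rm P}$
and $\langle\varphi,\varphi\rangle_\mu$ are non-negative, and
${\rm I}(\varphi)^2\le{\rm P}\,\langle\varphi,\varphi\rangle_\mu$. In particular,
\begin{equation}\label{eq:mean}
 2\,{\rm I}(\varphi)\le{\rm P}+\langle\varphi,\varphi\rangle_\mu .
\end{equation}
\end{theorem}

This is a short consequence of the Poincar\'e inequality for even functions from
\cite{CFM}. Its value lies in its equality cases. For a suitable $\varphi$, they
include all round cylinders $\{x:|\pi x|\le w\}$, where $\pi\neq0$ is an
orthogonal projection, whatever the rank of $\pi$ and the value of $w$. We
mention two related ideas. Eskenazis and Moschidis \cite{EM} subtracted a
multiple of $|x|^2$ before applying a Poincar\'e inequality, and Livshyts
\cite{Liv} bounded the concavity power of a set from below in terms of its
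Gaussian torsional rigidity.

\paragraph{Small-ball estimates.}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be a symmetric convex set with inradius $w$ and
$\gamma(K)\le1/2$. Then, for every $t\in[0,1]$,
\begin{equation}\label{eq:main}
 \gamma(tK)\le\Bigl(t\,e^{(1-t^2)/2}\Bigr)^{w^2}\gamma(K)
 \le\bigl(\sqrt e\,t\bigr)^{w^2}\gamma(K).
\end{equation}
For no $t\in(0,1)$ can $te^{(1-t^2)/2}$ be replaced by a smaller number
independent of $n$ and $K$, even if $w$ is assumed to be large.
\end{theorem}

Since $te^{(1-t^2)/2}\le e^{-(1-t)^2}$, the first bound is informative for every
$t<1$. We shall deduce it from a statement with no hypothesis on the measure. We
say that a seminorm $N\not\equiv0$ on $\R^n$ is admissible if $N(x)\le|x|$ for
every $x$, and we write
\[
 k=k(N)=\int_{\R^n}N^2\di\gamma .
\]
The basic example is $N=w\|\cdot\|_K$, where $\|\cdot\|_K$ is the gauge of $K$.
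For a round cylinder, $N(x)=|\pi x|$ and $k$ is the rank of $\pi$.

\begin{theorem}\label{thm:slope}
For every admissible seminorm $N$ and every $r>0$,
\begin{equation}\label{eq:slope}
 r\,\frac{\mathrm d}{\mathrm dr}\log\gamma\{N\le r\}
 \ge\int_{\R^n}(N^2-r^2)_+\di\gamma .
\end{equation}
Consequently, $r\mapsto r^{-k}e^{r^2/2}\,\gamma\{N\le r\}$ is non-decreasing on
$(0,\infty)$.
\end{theorem}

\paragraph{Extremality of cylinders and stability.}
Vershynin also asked whether, among symmetric convex sets of given measure and
inradius, round cylinders lose measure most slowly under shrinking. This was
disproved in \cite{LO}. It turns out that cylinders are exactly extremal if one
prescribes $k$ and considers Laplace transforms.

\begin{theorem}\label{thm:laplace}
For every admissible seminorm $N$ and every $\lambda>0$,
\begin{equation}\label{eq:laplace}
 \int_{\R^n}e^{-\lambda N^2/2}\di\gamma\le(1+\lambda)^{-k/2}.
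\end{equation}
Equality holds if and only if $N(x)=|\pi x|$ for an orthogonal projection $\pi$.
\end{theorem}

This gives sharp bounds for the moments of $N$ of orders between $-k$ and $4$
(Corollary~\ref{cor:moments}). Negative moments were estimated in \cite{KV,LO}
up to absolute constants, both in the bound and in the range of orders.

Our last application concerns \eqref{eq:B} itself. Herscovici, Livshyts, Rotem,
and Volberg \cite{HLRV} proved that if the deficit in \eqref{eq:B} between fixed
dilation factors is at most $\varepsilon$, then either
$w\le C\sqrt n\,\varepsilon^{1/(n+1)}$ or
$w\ge c\sqrt{\log(c/(n^2\varepsilon))}$. We remove the dimension from both
alternatives.

\begin{theorem}\label{thm:stability}
For every $L>0$ there exists $c_L>0$, depending only on $L$, such that every
symmetric convex set $K\subset\R^n$ with inradius $w$ satisfies
\begin{equation}\label{eq:stability}
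 \log\frac{\gamma(K)^2}{\gamma(e^{-L}K)\,\gamma(e^{L}K)}
 \ge c_L\,\frac{w^2e^{-w^2/2}}{\sqrt{w^2+4}} .
\end{equation}
In particular, if the left-hand side is at most $\varepsilon$, then either
$w^2\le C_L\,\varepsilon$ or $w^2\ge2\log(1/\varepsilon)-C_L$. The orders
$\varepsilon$ and $\log(1/\varepsilon)$ are optimal.
\end{theorem}

\paragraph{Structure of the paper.}
Section 2 contains the proof of Theorem~\ref{thm:mult} and its comparison with
\eqref{eq:AU}. In Section 3 we test \eqref{eq:mean} on a truncated squared
seminorm, and obtain Theorems~\ref{thm:slope} and~\ref{thm:main} from a maximum
principle. Theorem~\ref{thm:laplace} and the moment bounds are proved in
Section 4, and Theorem~\ref{thm:stability} in Section 5.

\section{A concavity principle along dilations}

We first collect the facts that we take from the literature. The Brascamp--Lieb
inequality \cite{BL76} implies that, if a probability measure $\nu$ has a
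smooth, positive, log-concave density with respect to $\gamma$, then
\begin{equation}\label{eq:BL}
 \Var_\nu(f)\le\int|\nabla f|^2\di\nu
\end{equation}
for every $f\in C^1(\R^n)\cap L^2(\nu)$. We shall also use a theorem of
Kwapie\'n \cite{Kw}: the median of a convex function $f\in L^1(\gamma)$ with
respect to $\gamma$ is at most $\int f\di\gamma$.

An even log-concave function $g$ satisfies $g\le g(0)$. Therefore functions of
polynomial growth are integrable with respect to each $\mu_\tau$.

The following lemma is the key step in \cite{CFM}. We include a proof by the
rotation argument of Brascamp and Lieb \cite{BL75}; see \cite{CLR} for its
history and for extensions.

\begin{lemma}\label{lem:even}
For every test function $\varphi$ one has
$\langle\varphi,\varphi\rangle_\mu\ge0$.
\end{lemma}

\begin{proof}
Suppose first that $g$ is smooth and positive and that $\varphi$ is smooth. Let
$X,Y$ be independent with law $\mu$, and put $U=(X+Y)/\sqrt2$ and
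$V=(X-Y)/\sqrt2$. Given $U=u$, the density of $V$ with respect to $\gamma$ is
proportional to
\[
 v\mapsto g\Bigl(\frac{u+v}{\sqrt2}\Bigr)\,g\Bigl(\frac{u-v}{\sqrt2}\Bigr),
\]
which is even and log-concave. The difference $\varphi(X)-\varphi(Y)$ is an odd
function of $V$, so its conditional mean vanishes. Applying \eqref{eq:BL}
conditionally on $U$, we get
\[
 2\Var_\mu(\varphi)=\E\bigl(\varphi(X)-\varphi(Y)\bigr)^2
 \le\frac12\,\E\,|\nabla\varphi(X)+\nabla\varphi(Y)|^2
 =\int|\nabla\varphi|^2\di\mu .
\]
The last equality holds because $\nabla\varphi$ is odd and $\mu$ is even.

In general, convolve $g$ with a centered Gaussian density of small variance, and
$\varphi$ with an even, compactly supported mollifier. Evenness, log-concavity,
and the growth bounds are preserved, and the claim follows by dominated
convergence.
\end{proof}

We now express ${\rm P}$ and ${\rm I}$ through the same bilinear form. The
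pairing of dilations with the function $|x|^2$ is also used in \cite{CFM} and in
\cite[Sections 4 and 5]{AU}.

\begin{proposition}\label{prop:derivatives}The function $\Sc$ is smooth. Moreover, if $q(x)=|x|^2$, then
\[
 {\rm I}(\varphi)=\langle q,\varphi\rangle_\mu
 \quad\text{for every test function }\varphi,
 \qquad\text{and}\qquad {\rm P}=\langle q,q\rangle_\mu .
\]
\end{proposition}

\begin{proof}
The substitution $x=e^\tau y$ gives
\[
 \int\varphi(x)\,g(e^{-\tau}x)\di\gamma(x)
 =\frac{e^{n\tau}}{(2\pi)^{n/2}}\int\varphi(e^\tau y)\,g(y)\,
 e^{-e^{2\tau}|y|^2/2}\di y .
\]
For $\varphi\equiv1$ the right-hand side is smooth and positive, so $\Sc$ is
smooth. For general $\varphi$ and fixed $\tau$, the function $\varphi$ is
differentiable at $e^\tau y$ for almost every $y$, and its difference quotients
in $\tau$ are bounded by a polynomial in $|y|$. We may thus differentiate under
the integral sign. Returning to the variable $x$, the derivative equals
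\[
 \int\bigl((n-q)\varphi+\langle x,\nabla\varphi\rangle\bigr)\,
 g(e^{-\tau}x)\di\gamma(x).
\]
Taking $\varphi\equiv1$ we find $\Sc'(\tau)=n-\int q\di\mu_\tau$. The quotient
rule then yields
\[
 {\rm I}(\varphi)=\int\langle x,\nabla\varphi\rangle\di\mu-\Cov_\mu(q,\varphi)
 =\langle q,\varphi\rangle_\mu .
\]
Finally, ${\rm P}=-\Sc''(0)={\rm I}(q)=\langle q,q\rangle_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
By Lemma~\ref{lem:even}, the form $\langle\cdot,\cdot\rangle_\mu$ is positive
semi-definite on test functions. Apply the Cauchy--Schwarz inequality to $q$ and
$\varphi$, and use Proposition~\ref{prop:derivatives}. Inequality
\eqref{eq:mean} is the expansion of
$\langle q-\varphi,q-\varphi\rangle_\mu\ge0$.
\end{proof}

We end the section with two remarks, which are not used in the proofs. Let $g$
be the indicator function of a smooth, strictly convex symmetric body $K$ with
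outer unit normal $\nu_K$, and let $\rho=\langle x,\nu_K\rangle$. In terms of
the forms in \eqref{eq:AU}, taken with respect to $\gamma$, one has
$\gamma(K)\,{\rm I}(\varphi)=\langle\rho,\varphi\rangle_{\rm I}$ and
\[
 \gamma(K)\,{\rm P}=\langle\rho,\rho\rangle_{\rm P}
 -\int_{\partial K}\rho\di\gamma,\qquad
 \gamma(K)\,\langle\varphi,\varphi\rangle_\mu
 =\langle\varphi,\varphi\rangle_{\rm BL}
 -\frac12\int_K|\nabla\varphi|^2\di\gamma ,
\]
where the boundary integral is with respect to Gaussian surface measure. Thus
the interaction term is unchanged, while both factors have decreased.

Next, let $K=\{|\pi x|\le w\}$ and $\varphi=|\pi x|^2$. Under $\mu$, the
function $q-\varphi$ is a chi-square variable with $n-\mathrm{rank}\,\pi$
degrees of freedom. Hence $\langle q-\varphi,q-\varphi\rangle_\mu=0$, and
\eqref{eq:mean} is an equality. This motivates the test functions chosen below.

\section{A maximum principle and the small-ball conjecture}

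Throughout this section $N$ is an admissible seminorm. In particular,
$|\nabla N|\le1$ almost everywhere. For $s>0$ we set
\[
 K_s=\{N^2\le s\},\qquad F(s)=\gamma(K_s),\qquad
 \alpha(s)=\frac{2sF'(s)}{F(s)},
\]
and we denote by $\gamma_s$ the measure $\gamma$ conditioned on $K_s$. Since
$e^\tau K_s=K_{se^{2\tau}}$, differentiation in $\tau$ corresponds to the
operator $2s\,\mathrm d/\mathrm ds$. By Proposition~\ref{prop:derivatives}, the
functions $F>0$ and $\alpha\ge0$ are smooth. If $g$ is the indicator function of
$K_s$, then $\mu=\gamma_s$ and
\begin{equation}\label{eq:PI}
 {\rm P}=-2s\,\alpha'(s),\qquad
 {\rm I}(\varphi)=2s\,\frac{\mathrm d}{\mathrm ds}\int\varphi\di\gamma_s .
\end{equation}
The (B)-inequality says that $\alpha$ is non-increasing. The next proposition,
which is the main step of the paper, quantifies this.

\begin{proposition}\label{prop:key}
For all $0<s_0\le s$,
\begin{equation}\label{eq:key}
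 \alpha(s_0)-\alpha(s)\ge\int(N^2-s_0)_+\di\gamma_s .
\end{equation}
\end{proposition}

\begin{proof}
Fix $s_0$ and consider the test function $\varphi=\max\{N^2,s_0\}$. For
$s\ge s_0$ let
\[
 m(s)=\int\varphi\di\gamma_s,\qquad \beta(s)=\alpha(s)+m(s).
\]
As $m(s_0)=s_0$, the inequality \eqref{eq:key} is equivalent to
$\beta(s)\le\beta(s_0)$. We claim that
\begin{equation}\label{eq:nonlocal}
 2sF(s)\,\beta'(s)\le\int_{s_0}^sF(v)\bigl(\beta(v)-\beta(s)\bigr)\di v
 \qquad\text{for every }s>s_0 .
\end{equation}

To begin with,
\[
 F(s)m(s)=s_0F(s_0)+\int_{s_0}^svF'(v)\di v .
\]
Hence $m$ is smooth on $[s_0,\infty)$ and $2s\,m'(s)=\alpha(s)(s-m(s))$. By
\eqref{eq:PI} and \eqref{eq:mean},
\begin{equation}\label{eq:three}
 2s\,\beta'(s)={\rm I}(\varphi)-{\rm P}
 \le\frac12\int|\nabla\varphi|^2\di\gamma_s-{\rm I}(\varphi)
 -\Var_{\gamma_s}(\varphi).
\end{equation}
We multiply by $F(s)$ and treat the three terms on the right in turn.

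Almost everywhere, $\nabla\varphi=0$ on $K_{s_0}$ and
$|\nabla\varphi|^2\le4N^2$ outside $K_{s_0}$. Therefore
\begin{equation}\label{eq:term1}
 \frac{F(s)}2\int|\nabla\varphi|^2\di\gamma_s
 \le\int_{s_0}^s2vF'(v)\di v=\int_{s_0}^sF(v)\,\alpha(v)\di v .
\end{equation}
Next, $\varphi\ge s_0$ and $\{\varphi\le v\}=K_v$ for $v\ge s_0$. Fubini's
theorem then gives
\begin{align*}
 \int_{s_0}^sF(v)\di v&=\int_{K_s}(s-\varphi)\di\gamma=F(s)\bigl(s-m(s)\bigr),\\
 \int_{s_0}^sF(v)m(v)\di v&=\int_{K_s}\varphi\,(s-\varphi)\di\gamma
 =F(s)\Bigl(m(s)\bigl(s-m(s)\bigr)-\Var_{\gamma_s}(\varphi)\Bigr).
\end{align*}
Since ${\rm I}(\varphi)=\alpha(s)(s-m(s))$, these identities imply
\begin{equation}\label{eq:term23}
 F(s)\,{\rm I}(\varphi)=\int_{s_0}^sF(v)\,\alpha(s)\di v,\qquad
 F(s)\Var_{\gamma_s}(\varphi)=\int_{s_0}^sF(v)\bigl(m(s)-m(v)\bigr)\di v .
\end{equation}
Inserting \eqref{eq:term1} and \eqref{eq:term23} into \eqref{eq:three} proves
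\eqref{eq:nonlocal}.

It remains to apply a maximum principle. Fix $s>s_0$ and $\varepsilon>0$, and
let $s_1$ be a maximum point of $v\mapsto\beta(v)-\varepsilon v$ on $[s_0,s]$.
Suppose that $s_1>s_0$. Then $\beta'(s_1)\ge\varepsilon$, and
$\beta(v)\le\beta(s_1)$ for every $v\in[s_0,s_1]$. At $s_1$ the left-hand side
of \eqref{eq:nonlocal} is therefore positive, while the right-hand side is not.
This contradiction shows that $s_1=s_0$, so
$\beta(s)\le\beta(s_0)+\varepsilon(s-s_0)$. Letting $\varepsilon\to0$ finishes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slope}]
In \eqref{eq:key} we use $\alpha(s)\ge0$ and let $s\to\infty$. The sets $K_s$
increase to $\R^n$, so
\begin{equation}\label{eq:alpha}
 \alpha(s_0)\ge\int_{\R^n}(N^2-s_0)_+\di\gamma\qquad\text{for every }s_0>0 .
\end{equation}
With $s_0=r^2$ this is \eqref{eq:slope}. The right-hand side of
\eqref{eq:slope} is at least $k-r^2$, which equals
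$r\frac{\mathrm d}{\mathrm dr}\log(r^ke^{-r^2/2})$. The monotonicity statement
follows.
\end{proof}

We are ready to prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The seminorm $N=w\|\cdot\|_K$ is admissible, because $K$ contains the centered
ball of radius $w$. We may assume $t>0$, and then $tK=\{N\le tw\}$. Comparing
$r=tw$ with $r=w$ in Theorem~\ref{thm:slope}, we obtain
\begin{equation}\label{eq:general}
 \gamma(tK)\le t^{k}\,e^{w^2(1-t^2)/2}\,\gamma(K).
\end{equation}
The distribution function of $N$ is continuous and strictly increasing on
$[0,\infty)$. Hence $\gamma(K)\le1/2$ means that $w$ is at most the median of
$N$. By Kwapie\'n's theorem,
\[
 w\le\int N\di\gamma\le\sqrt k .
\]
Thus $t^k\le t^{w^2}$, and \eqref{eq:main} follows from \eqref{eq:general}.

For optimality, let $B_n\subset\R^n$ be the centered ball of measure $1/2$, and
let $w_n$ be its radius. The law of large numbers gives $w_n^2/n\to1$. Bounding
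the Gaussian density on $tB_n$ by its minimum, we find
\[
 \gamma(tB_n)\ge\frac{(t^2w_n^2/2)^{n/2}\,e^{-t^2w_n^2/2}}{\Gamma(n/2+1)} .
\]
By Stirling's formula,
\[
 \liminf_{n\to\infty}\Bigl(\frac{\gamma(tB_n)}{\gamma(B_n)}\Bigr)^{1/w_n^2}
 \ge t\,e^{(1-t^2)/2},
\]
as required.
\end{proof}

Letting $t\to0$ in the last display shows that the constant $\sqrt e$ in
\eqref{eq:main} is optimal too. Since our bounds do not involve $n$, they pass
to infinite dimensions.

\begin{corollary}\label{cor:banach}
Let $X$ be a centered Gaussian vector in a separable Banach space, and suppose
that $\sigma^2=\sup_{\|f\|_*\le1}\E f(X)^2$ is positive. Put
$M=(\E\|X\|^2)^{1/2}$. Then, for every $t\in(0,1]$,
\[
 \PP(\|X\|\le tM)\le\Bigl(t\,e^{(1-t^2)/2}\Bigr)^{M^2/\sigma^2}\,\PP(\|X\|\le M).
\]
\end{corollary}

\begin{proof}
Choose functionals $f_1,f_2,\dots$ in the dual unit ball such that
$\|x\|=\sup_i|f_i(x)|$ for all $x$. For large $j$, the variable
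$Z_j=\sigma^{-1}\max_{i\le j}|f_i(X)|$ is distributed as an admissible seminorm
under the standard Gaussian measure on $\R^j$. With $r=M/\sigma$,
Theorem~\ref{thm:slope} gives
\[
 \PP(Z_j\le tr)\le t^{\E Z_j^2}\,e^{r^2(1-t^2)/2}\,\PP(Z_j\le r).
\]
As $j\to\infty$, the variables $Z_j$ increase to $\|X\|/\sigma$ and
$\E Z_j^2\to r^2$, which proves the claim.
\end{proof}

\section{Extremality of round cylinders}

We now apply \eqref{eq:mean} to a weight of Gaussian type instead of an
indicator function. In this case it becomes an ordinary differential
inequality.

\begin{proof}[Proof of Theorem~\ref{thm:laplace}]
For $\lambda\ge0$ let
\[
 Z(\lambda)=\int e^{-\lambda N^2/2}\di\gamma,\qquad
 \di\nu_\lambda=\frac{e^{-\lambda N^2/2}}{Z(\lambda)}\di\gamma,\qquad
 a(\lambda)=\int N^2\di\nu_\lambda .
\]
Then $a(0)=k$, $(\log Z)'=-a/2$, and $a'=-\Var_{\nu_\lambda}(N^2)/2$.

We use Theorem~\ref{thm:mult} with $g=e^{-\lambda N^2/2}$ and $\varphi=N^2$.
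Dilating $g$ by $e^\tau$ replaces $\lambda$ by $\lambda e^{-2\tau}$. Hence
$\Sc'(\tau)=\lambda e^{-2\tau}a(\lambda e^{-2\tau})$, and
\[
 {\rm P}=2\lambda(a+\lambda a'),\qquad {\rm I}(\varphi)=-2\lambda a',\qquad
 \langle\varphi,\varphi\rangle_{\nu_\lambda}\le2a+2a',
\]
where the last bound uses $|\nabla N|\le1$. Substituting into \eqref{eq:mean}
gives
\[
 0\le(1+\lambda)a+(1+\lambda)^2a'=(1+\lambda)\bigl((1+\lambda)a\bigr)' .
\]
It follows that $a(\lambda)\ge k/(1+\lambda)$. Integrating $(\log Z)'=-a/2$ from
$0$ to $\lambda$ yields \eqref{eq:laplace}.

If $N(x)=|\pi x|$, then $N^2$ is a chi-square variable with $k$ degrees of
freedom, and equality holds. Conversely, assume equality for some $\lambda_0>0$.
Then $a(\lambda)=k/(1+\lambda)$ on $[0,\lambda_0]$, so $a'(0)=-k$. By
Lemma~\ref{lem:even} with $g\equiv1$,
\[
 2k=\Var_\gamma(N^2)\le\frac12\int|\nabla(N^2)|^2\di\gamma
 \le2\int N^2\di\gamma=2k ,
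\]
so both inequalities are equalities. Let $\varphi_j$ be the component of degree
$j$ in the Hermite expansion of $N^2$. Only even $j$ occur, and the first
equality reads $\sum_{j\ge2}(j/2-1)\|\varphi_j\|_{L^2(\gamma)}^2=0$. Thus $N^2$
is a polynomial of degree two. By homogeneity, $N(x)^2=\langle Ax,x\rangle$ for
a symmetric matrix $A$. The second equality now says that
$|Ax|^2=\langle Ax,x\rangle$ for almost every $x$. Hence $A^2=A$, and $A$ is an
orthogonal projection.
\end{proof}

For real $k>0$, let $\chi_k^2$ be the gamma variable with
$\E e^{-\lambda\chi_k^2/2}=(1+\lambda)^{-k/2}$. Its square root has moments
$\E\chi_k^p=2^{p/2}\,\Gamma(\frac{k+p}2)/\Gamma(\frac k2)$ for $p>-k$.

\begin{corollary}\label{cor:moments}
Let $N$ be an admissible seminorm. If $-k<p\le2$ and $p\ne0$, then
\[
 \Bigl(\int N^p\di\gamma\Bigr)^{1/p}\ge\bigl(\E\chi_k^p\bigr)^{1/p}.
\]
For $2\le p\le4$ the reverse inequality holds. Round cylinders give equality for
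all these values of $p$.
\end{corollary}

\begin{proof}
Define
\[
 \psi_p(y)=\begin{cases}e^{-y}&\text{if }p<0,\\
 1-e^{-y}&\text{if }0<p<2,\\
 e^{-y}-1+y&\text{if }2<p<4.\end{cases}
\]
By scaling, there is $c_p>0$ such that
$z^{p/2}=c_p\int_0^\infty\psi_p(\lambda z/2)\,\lambda^{-1-p/2}\di\lambda$ for all
$z>0$. Apply this formula to $z=N^2$ and to $z=\chi_k^2$, and take expectations
using Tonelli's theorem. The two variables have the same mean, so
\eqref{eq:laplace} gives $\int N^p\di\gamma\le\E\chi_k^p$ in the first and third
ranges, and the opposite inequality in the second. The case $p=2$ is the
definition of $k$, and $p=4$ follows by continuity.
\end{proof}

The restriction $p>-k$ cannot be relaxed, since the moment of order $-k$ is
infinite for a round cylinder.

\section{Stability for the (B)-inequality}

In this last section we combine \eqref{eq:key} with \eqref{eq:alpha} to prove
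Theorem~\ref{thm:stability}. We keep the notation of Section 3, with
$N=w\|\cdot\|_K$.

\begin{lemma}\label{lem:strip}
For every $s>0$,
\[
 \alpha(s)\ge\delta(s):=\sqrt{\frac8\pi}\,\frac{e^{-s/2}}{\sqrt{s+4}} .
\]
\end{lemma}

\begin{proof}
There is $\theta\in\sph^{n-1}$ with $w\theta\in\partial K$. A supporting
hyperplane of $K$ at this point also supports the centered ball of radius $w$.
By symmetry, $K\subset\{|\langle x,\theta\rangle|\le w\}$, that is,
$N(x)\ge|\langle x,\theta\rangle|$. From \eqref{eq:alpha} we get
\[
 \alpha(s)\ge\int\bigl(\langle x,\theta\rangle^2-s\bigr)_+\di\gamma
 =\frac{e^{-s/2}}{\sqrt{2\pi}}\int_0^\infty\frac{v\,e^{-v/2}}{\sqrt{s+v}}\di v .
\]
The function $ve^{-v/2}/4$ is a probability density on $(0,\infty)$ with mean
$4$. By Jensen's inequality, the last integral is at least $4/\sqrt{s+4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Put $s=w^2$, $s_0=se^{-L}$, and $s_1=se^{-L/2}$, and let $\Delta$ denote the
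left-hand side of \eqref{eq:stability}. The derivative of
$\log\gamma(e^\tau K)$ is $\alpha(se^{2\tau})$, and $\alpha$ is non-increasing.
Therefore
\[
 \Delta=\int_{-L}^0\alpha(se^{2\tau})\di\tau-\int_0^L\alpha(se^{2\tau})\di\tau
 \ge\int_{-L}^0\bigl(\alpha(se^{2\tau})-\alpha(s)\bigr)\di\tau
 \ge\frac L2\bigl(\alpha(s_0)-\alpha(s)\bigr).
\]
Restricting the integral in \eqref{eq:key} to $K_s\setminus K_{s_1}$ gives
\[
 \alpha(s_0)-\alpha(s)\ge(s_1-s_0)\Bigl(1-\frac{F(s_1)}{F(s)}\Bigr).
\]
Moreover, by Lemma~\ref{lem:strip},
\[
 \log\frac{F(s)}{F(s_1)}=\int_{s_1}^s\frac{\alpha(v)}{2v}\di v
 \ge\frac L4\,\alpha(s)\ge\frac L4\,\delta(s).
\]
Since $0<\delta(s)<1$, concavity yields
$1-e^{-L\delta(s)/4}\ge\delta(s)(1-e^{-L/4})$. These estimates together prove
\eqref{eq:stability} with
\[
 c_L=\sqrt{2/\pi}\;L\,\bigl(e^{-L/2}-e^{-L}\bigr)\bigl(1-e^{-L/4}\bigr).
\]

Suppose now that $\Delta\le\varepsilon$. If $w\le1$, then
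$w^2\le\sqrt{5e}\,\varepsilon/c_L$. If $w\ge1$, then
$e^{-w^2/2}\le\sqrt5\,\varepsilon/c_L$. These are the two alternatives in the
statement.

Finally, consider the strip $K=\{|x_1|\le w\}$. As $w\to0$ with $t$ fixed,
\[
 \log\gamma(tK)=\log\bigl(\sqrt{2/\pi}\,tw\bigr)-t^2w^2/6+O(w^4),
\]
so $\Delta=(\cosh2L-1)\,w^2/3+O(w^4)$. For large $w$,
\[
 \Delta\le-2\log\gamma(e^{-L}K)\le4\exp\bigl(-e^{-2L}w^2/2\bigr).
\]
Hence, for small $\varepsilon$, there are strips with $\Delta\le\varepsilon$ and
$w^2$ of order $\varepsilon$, and others with $\Delta\le\varepsilon$ and $w^2$
of order $\log(1/\varepsilon)$. Neither order can be improved.
\end{proof}

\end{document}
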